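\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Ad}{\mathbf A}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathscr X}
\newcommand{\LL}{\mathcal L}
\newcommand{\half}{\tfrac12}
\newcommand{\wt}{\mathrm w}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

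\title[$p$-adic Rankin--Selberg $L$-functions]{$p$-adic Rankin--Selberg $L$-functions for $\GL(m)\times\GL(n)$\\ under the Panchishkin condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct bounded $p$-adic $L$-functions for Rankin--Selberg products of regular weight on $\GL(m)\times\GL(n)$, in all ranks and over arbitrary number fields. We assume a compatibility between the archimedean places, which is void over $\QQ$ and for $m+n$ odd. The weights need not be balanced. The only hypothesis at $p$ is Panchishkin's condition on the product, so neither factor has to be nearly ordinary or of finite slope. The measure interpolates all critical values, with the factors of Coates and Perrin-Riou and one period for each sign.
\end{abstract}

\maketitle
{\footnotesize\setcounter{tocdepth}{1}\tableofcontents}

\section*{Introduction}

Let $p$ be a prime, let $F$ be a number field, and let $\Pi$ and $\Sigma$ be cohomological cuspidal automorphic representations of $\GL_m(\Ad_F)$ and $\GL_n(\Ad_F)$, where
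\[
m\geq n\geq1,\qquad m\geq2 .
\]
Coates, Perrin-Riou and Panchishkin \cite{CPR,Co,Pa} predict that a bounded $p$-adic measure interpolates the critical values of the twists of $L(s,\Pi\times\Sigma)$, as soon as the Newton and Hodge polygons of the tensor product meet at one particular vertex.

Following \cite{Sch,KMS}, Januszewski \cite[Theorem A]{Jan} constructed such a measure under three hypotheses: $m=n+1$, the weights are balanced (they interlace), and $\Pi$ and $\Sigma$ are nearly ordinary. Liu and Sun \cite{LS} computed the factors at $p$ and at $\infty$ for all critical twists in this setting. D.~Liu \cite{Liu} recently treated balanced ordinary products with $m=n$ over fields containing a CM field. Under Panchishkin's condition alone there are constructions for $\GL(2)\times\GL(2)$ \cite{Hi88}, for $\GL(3)$ over $\QQ$ \cite{LW} (see \cite{DRo} for small slope), and for representations of $\GL(2k)$ with a Shalika model \cite{DJR}. In this paper we remove all three hypotheses when the weights are regular, subject to condition (iii) below.

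\medskip\noindent{\bf Abelian $p$-adic interpolation.}
Identify $\CC$ with $\CC_p$, so that each embedding $\tau:F\to\CC$ induces a place $v(\tau)\mid p$. Let $a_{\tau,1}>\dots>a_{\tau,m}$ and $a'_{\tau,1}>\dots>a'_{\tau,n}$ be the infinitesimal characters of $\Pi$ and $\Sigma$. Normalize the twists so that $a_{\tau,i}+a'_{\tau,k}\in\half+\ZZ$ and $s=\half$ is critical. List the numbers $a_{\tau,i}$ and $-a'_{\tau,k}$ in decreasing order, and replace the former by the letter $a$ and the latter by $b$. This is the \emph{word} at $\tau$. The balanced case is that of the word $abab\cdots a$.

For $v\mid p$, the \emph{slopes} of a Weil--Deligne representation are the valuations of its Frobenius eigenvalues, scaled so that $|\cdot|_v^s$ has slope $s$. Let $W_v^+$ be the part of positive slope of the parameter of $\Pi_v\times\Sigma_v$, and put
\[
\LL(\Pi,\Sigma)=\prod_\tau\ \prod_{c=a_{\tau,i}+a'_{\tau,k}>0}\frac{\Gamma(c+\half)}{(2\pi\sqrt{-1})^{c+1/2}}\cdot\prod_{v\mid p}\gamma(\half,W_v^+,\psi_v)^{-1}\cdot L^{(p\infty)}(\half,\Pi\times\Sigma).
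\]
Up to a constant, this is the modified $L$-value of Coates and Perrin-Riou.

Let $C$ be the Galois group of the maximal abelian extension of $F$ which is unramified outside $p$, also at infinity. Let $\XX$ be the set of Hecke characters $x=\chi|\cdot|^j$, where $j\in\ZZ$ and $\chi$ has finite order, is unramified outside $p\infty$, and equals $\mathrm{sgn}^j$ at each real place. The $p$-adic avatar $x^\flat$ is a character of $C$. We call $x$ \emph{critical} if $\half$ is critical for $\Pi\times\Sigma x$.

\begin{introtheorem}\label{main}
Assume the following.
\begin{itemize}
\item[(i)] $\Pi$ and $\Sigma$ have regular weight: consecutive $a_{\tau,i}$ differ by at least $2$, and so do consecutive $a'_{\tau,k}$.
\item[(ii)] Panchishkin's condition holds at every $v\mid p$: the number $d_v$ of positive $a_{\tau,i}+a'_{\tau,k}$ is the same for all $\tau$ above $v$, and the mean over these $\tau$ of their sum equals the sum of the $d_v$ largest slopes of $\Pi_v\times\Sigma_v$.
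\item[(iii)] Either $F$ has a $p$-ordinary CM type, or the last letter of $u$ is the same for all embeddings whose word has the form $uu^{\rm rev}$ or, if $F$ is totally real, $u\,ab\,u^{\rm rev}$ or $u\,ba\,u^{\rm rev}$.
\end{itemize}
Then there are a period $\Omega\in\CC^\times$ and a unique bounded $\CC_p$-valued measure $\mu_{\Pi\times\Sigma}$ on $C$ such that for every critical $x\in\XX$,
\[
\int_C x^\flat\,d\mu_{\Pi\times\Sigma}\;=\;\frac{\LL(\Pi,\Sigma x)}{\Omega}\;\in\;\Qb .
\]
\end{introtheorem}

Characters of other signs are covered by twisting $\Sigma$. Twists of finite order preserve the hypotheses, unless $F$ is totally real and $mn$ is odd; in that case criticality depends on the sign.

Condition (iii) is automatic if $m+n$ is odd, if $n=1$, if the weights are parallel, or if $F$ has only one place above $p$. It is also automatic if $F$ contains an imaginary quadratic field in which $p$ splits. In particular we obtain

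\begin{introcorollary}
The conclusion of Theorem \ref{main} holds under {\rm(i)} and {\rm(ii)} alone for all products $\GL(m)\times\GL(n)$ over $\QQ$, and for standard $L$-functions of $\GL(m)$ over every number field.
\end{introcorollary}

Condition (ii) is much weaker than near ordinarity. For the word $a^kb^na^k$ over $\QQ$, it only asks that the Hecke operator of the $(k,k)$-parabolic have a unit eigenvalue on $\Pi_p$. Thus $\Pi_p$ may be induced from two supercuspidal representations, and $\Sigma_p$ is arbitrary.

The full conjecture has neither (i) nor (iii), and we do not prove it. For weights at distance $1$ our argument would need the non-vanishing of auxiliary central values. So the balanced results of \cite{Jan,LS,Liu} in non-regular weight are not contained in Theorem \ref{main}. We also do not descend $\mu_{\Pi\times\Sigma}$ to a finite extension of $\QQ_p$, or compare $\Omega$ with Deligne's period.

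\medskip\noindent{\bf The method.}
We insert representations $A$ and $B$, built from Hecke characters, to obtain a balanced pair
\[
(\Pi\boxplus Ax^{-1},\ \Sigma x\boxplus B)\quad\text{on }\GL(N+1)\times\GL(N).
\]
The factors $\Pi\times B$ and $A\times\Sigma$ of its $L$-function violate Panchishkin's condition in general, but they do not depend on $x$. In exchange, both Eisenstein classes move with $x$. They lie in families which are ordinary for a parabolic subgroup, and these families are normalized only up to unknown functions of $x$. We determine these functions by pairing each family with a constant class, which produces only Hecke $L$-values. The result is a meromorphic $p$-adic $L$-function. Twisting $A$ and $B$ by characters of finite order moves its denominator away from any given point, so it is a measure.

Several ingredients adapt earlier ideas. Eisenstein classes in Rankin--Selberg modular symbols go back to Mahnkopf \cite{Ma}. Auxiliary Hecke characters are used for rationality questions in \cite{GH}, and cross ratios of $L$-values by Chen \cite{Ch}. Theorem \ref{birch} is due to Li, Liu, Su and Sun \cite{LLSS} for principal series. The use of open orbits follows \cite{Lo,LS}, and our support condition is a form of the partial modular symbols of \cite{DD}. At infinity we rely on \cite{Sun,JLS}.

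\medskip\noindent{\bf Outline of the paper.}
Section \ref{s:weights} analyses the hypotheses and constructs $A$ and $B$. Section \ref{s:birch} computes the local zeta integrals. Section \ref{s:eis} treats Eisenstein classes and their periods, and section \ref{s:ord} puts these classes in families. Section \ref{s:measures} pairs two families, and section \ref{s:L} proves Theorem \ref{main}.

\section*{Notation}

\noindent{\bf Fields and representations.}
$F_1$ is the largest totally real or CM subfield of $F$, $\Nm$ is the norm to $\QQ$, and $\bar\tau$ is the complex conjugate of $\tau$. A CM type lifted from $F_1$ is \emph{$p$-ordinary} if it is a union of fibres of $\tau\mapsto v(\tau)$. The character $\psi$ of $\Ad_F/F$ is obtained by the trace from that of $\Ad_\QQ/\QQ$ with real component $e^{2\pi\sqrt{-1}\,t}$. Smooth parabolic induction is normalized.

A \emph{block} is a cuspidal representation $\pi$ of some $\GL_k(\Ad_F)$ such that $\pi$ or $\pi|\cdot|^{1/2}$ is regular algebraic; $\Pi$ and $\Sigma$ are blocks. Its \emph{weights} $c_{\tau,1}>\dots>c_{\tau,k}$ form its infinitesimal character, where $|\cdot|^s$ has weight $s$. By \cite{Cl} (see also \cite{Pat}) they depend only on $\tau|_{F_1}$, and $c_{\tau,i}+c_{\bar\tau,k+1-i}=\wt(\pi)$ is constant. We call these two weights \emph{mirror images}. The twist $\pi|\cdot|^{-\wt(\pi)/2}$ is unitary, and the finite part of the regular algebraic twist is defined over a number field. Words and $\LL$ are defined in the same way for isobaric sums of blocks.

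A pair of blocks is \emph{non-central} if $\wt(\pi)+\wt(\pi')\neq0$. In that case
\begin{equation}\label{nonvan}
L^{(p\infty)}(\half,\pi\times\pi')\neq0\quad\text{if $\half$ is critical and the $L$-factors above $p$ are trivial},
\end{equation}
by \cite{JS,Sh} and the functional equation.

\smallskip\noindent{\bf Characters.}
For $x\in\XX$ we always write $j$ for its exponent. Then $x^\flat(y)=x(y)\Nm(y_\infty)^{-j}\Nm(y_p)^j$, and we identify $x$ with $x^\flat$. For $J\subseteq\ZZ$ put $\XX_J=\{x:j\in J\}$. The algebra $\Lambda=\OO_{\CC_p}[[C]][1/p]$ of bounded measures is the algebra of bounded analytic functions on the character space of $C$, a finite union of open polydiscs.

A set of characters is \emph{thin} if some non-zero-divisor of $\Lambda$ vanishes on it, and \emph{generic} means outside a thin set. We use the same words for products of character spaces. The characters of finite order are Zariski dense in every component. If $y\in C$ has infinite order, the characters whose value at $y$ lies in a given finite set form a thin set. Hence a generic character of finite order avoids given values on uniformizers at places $w\nmid p$, and is as ramified as we wish at each $v\mid p$.

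\section{Weights and slopes}\label{s:weights}

\subsection{Critical twists}

We speak of the \emph{odd case} if $F$ is totally real and $mn$ is odd.

\begin{lemma}\label{crit}
The point $\half$ is critical if and only if every $a_{\tau,i}+a'_{\tau,k}$ has sign opposite to that of its mirror image, with one exception. In the odd case, the sum $c$ of the middle weights belongs to a character $|\cdot|^c\mathrm{sgn}^\delta$ at each real place, and the condition is that $c>0$ if and only if $c+\half\equiv\delta\pmod2$.

The critical $x\in\XX$ are those for which $j$ lies in a certain interval, and they all give the same words.
\end{lemma}

\begin{proof}
A mirror pair $(c,\bar c)$ contributes $\Gamma_\CC(s+\max(c,\bar c))$ and $\Gamma_\CC(1-s-\min(c,\bar c))$ to the two sides of the functional equation. The exceptional character contributes $\Gamma_\RR(s+c+\delta)$ and $\Gamma_\RR(1-s-c+\delta)$. This proves the criterion. A twist by $x$ changes neither $c-\bar c$ nor $c-\delta\bmod2$. So $x$ is critical exactly when adding $j$ changes no sign.
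\end{proof}

Since $m\geq2$, we have $\Sigma x\not\cong\Pi^\vee|\cdot|^{\pm1/2}$ for critical $x$. Hence $L(s,\Pi\times\Sigma x)$ has no pole at $\half$.

\subsection{The Panchishkin condition}

Fix $v\mid p$. Let $\nu_1\geq\dots\geq\nu_m$ be the slopes of $\Pi_v$, and let $\bar a_i$ be the mean of $a_{\tau,i}$ over the $\tau$ above $v$. Then
\begin{equation}\label{NH}
\nu_1+\dots+\nu_k\leq\bar a_1+\dots+\bar a_k,\qquad\text{with equality for }k=m.
\end{equation}
This expresses the integrality of the normalized Hecke operators at $v$ (\cite{Hi98}, \cite[Proposition 1.1]{LS}). Indeed, the supercuspidal support of the generic representation $\Pi_v$, ordered by decreasing slope, occurs in a Jacquet module. This gives \eqref{NH} at the vertices of the left hand side, and concavity of the right hand side gives the rest.

A \emph{run} of a word is a maximal interval of equal letters.

\begin{lemma}\label{runs}
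Assume {\rm(i)} and {\rm(ii)}. Then the word at $\tau$ depends only on $v=v(\tau)$. The representation $\Pi_v$ is induced from irreducible generic representations $\sigma_R$, indexed by the runs $R$ of $a$'s. The slopes of $\sigma_R$ lie between the extreme $\bar a_i$ with $i\in R$, and their sum is $\sum_{i\in R}\bar a_i$. Likewise $\Sigma_v$ is induced from representations $\sigma'_{R'}$. Finally, $W_v^+$ is the sum of the parameters of the $\sigma_R\times\sigma'_{R'}$ with $R$ before $R'$.
\end{lemma}

\begin{proof}
Let $\nu'_k$ be the slopes of $\Sigma_v$. The $d_v$ largest $\nu_i+\nu'_k$ can be indexed by a Young diagram $D$. Apply \eqref{NH} along its rows and columns. This gives the first inequality in
\[
\sum_D(\nu_i+\nu'_k)\ \leq\ \operatorname*{mean}_\tau\sum_D(a_{\tau,i}+a'_{\tau,k})\ \leq\ \operatorname*{mean}_\tau\sum_{D_\tau}(a_{\tau,i}+a'_{\tau,k}),
\]
where $D_\tau$ indexes the positive terms. By (ii) both are equalities. So $D_\tau=D$ for all $\tau$ above $v$, and \eqref{NH} is an equality whenever $k$ ends a run. For such $k<m$, \eqref{NH} at $k\pm1$ gives $\nu_k\geq\bar a_k$ and $\nu_{k+1}\leq\bar a_{k+1}$. Thus $\nu_k-\nu_{k+1}\geq2$ by (i). Along a Zelevinsky segment the slope changes in steps of $1$, so each segment of $\Pi_v$ belongs to a single run. The lemma follows.
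\end{proof}

The slopes of $W_v^+$ are positive, so $L(s,W_v^+)$ has no pole at $\half$. Hence $\LL(\Pi,\Sigma x)$ is finite for critical $x$.

\subsection{Auxiliary representations}\label{ss:aux}

Fix a finite place $\ell\nmid p$ of $F$. Choose an imaginary quadratic field $K_0\not\subseteq F$ in which $p$ and the prime below $\ell$ split, and put $K=FK_0$. Each $\tau$ has two extensions $\tau^\pm$ to $K$, where $\tau^+$ induces a fixed embedding of $K_0$.

Let $c_{\tau,1}>\dots>c_{\tau,k}$ lie in one class of $\half\ZZ/\ZZ$ and depend only on $\tau|_{F_1}$. Suppose that for each $i$ the sum $c_{\tau,i}+c_{\bar\tau,k+1-i}$ is independent of $\tau$. Since $F_1K_0$ is a CM field, there is for each $i\leq k/2$ a Hecke character of $K$ with weight $c_{\tau,i}$ at $\tau^+$ and $c_{\tau,k+1-i}$ at $\tau^-$. Its automorphic induction is a block of rank $2$. For odd $k$, add a Hecke character of $F$ with the middle weights and any prescribed signs.

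We call the isobaric sum of these blocks a \emph{dihedral sum} with weights $c$. At $v\mid p$ it is induced from $k$ characters whose slopes are the means $\bar c_i$. At $\ell$ it is also induced from characters. After twists of finite order we assume:
\begin{equation}\label{ell}
\parbox{0.85\textwidth}{the characters at $\ell$ of all dihedral sums in use, together with their inverses, have distinct non-trivial restrictions to $\OO_\ell^\times$.}
\end{equation}

A pair $(\pi,\pi')$ of sums of blocks on $\GL_{N+1}\times\GL_N$ is \emph{balanced} if it has three properties. All its words are $(ab)^Na$. The point $\half$ is critical for each block of $\pi$ paired with each block of $\pi'$. Finally, the letter in position $i$ at $\tau$ has its mirror image in position $2N+2-i$ at $\bar\tau$. For totally real $F$ we allow the \emph{exception} that the three central letters are the middle weights of three blocks of odd rank.

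\begin{lemma}\label{completion}
Assume {\rm(i)--(iii)}. Let $J=\{0\}$, or let $J=\{0,j_1\}$ where $j_1=\pm1$ is critical and $(\Pi,\Sigma)$ is non-central. There are dihedral sums $A,B,\Pi_0,\Sigma_0$ such that for all $x\in\XX_J$ the pairs
\begin{align*}
P_0(x)&=(\Pi\boxplus Ax^{-1},\ \Sigma x\boxplus B),\\
P_1(x)&=(\Pi\boxplus Ax^{-1},\ \Sigma_0\boxplus B),\\
P_2(x)&=(\Pi_0\boxplus A,\ \Sigma\boxplus Bx^{-1})
\end{align*}
are balanced. The positions of the blocks in the word at $\tau$ depend only on $v(\tau)$. Each block of $\Sigma_0\boxplus B$ is non-central with $\Pi$, and each block of $\Pi_0\boxplus A$ is non-central with $\Sigma$. The weights, signs and positions do not depend on $\ell$.
\end{lemma}

\begin{proof}
\emph{Positions.} The \emph{type} of $\tau$ is its word, together with its membership in a fixed $p$-ordinary CM type if there is one. The type depends only on $\tau|_{F_1}$, and only on $v(\tau)$. Insert a new letter between any two equal neighbours. By Lemma \ref{crit}, the alternating word obtained at $\bar\tau$ is the reverse of that at $\tau$, also in the odd case.

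If $\tau$ and $\bar\tau$ have the same type, this word is a palindrome of odd length. Its central letter is the same for all such $\tau$. For $m+n$ even this is (iii), and for $m+n$ odd it is the letter of the factor of odd rank. Choose a large $N$ such that $(ab)^Na$ has this central letter. Complete each word to $(ab)^Na$ by \emph{outer} new letters, in a way which depends only on the type and is reversed by conjugation.

\emph{Numbers.} Put $j_1=1$ if $J=\{0\}$. We give each new letter a number $c$, congruent modulo $\ZZ$ to the old letters of its kind and depending only on $\tau|_{F_1}$, as follows.
\begin{itemize}
\item For a new $b$ between two old $a$'s, both $c$ and $c+j_1$ lie between them.
\item For a new $a$ between two old $b$'s, both $c$ and $c-j_1$ lie between them.
\item The outer letters are in decreasing order and far from their neighbours.
\item New $b$'s in mirror positions have sum $\wt(\Pi)-j_1$, and new $a$'s in mirror positions have sum $-\wt(\Sigma)+j_1$.
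\end{itemize}
The first two rules can be met because of (i). The last rule carries a valid choice to a valid choice.

If $F_1$ is totally real, the last rule may be inapplicable to one new letter: the central letter, or its neighbour in the odd case. Suppose it is a $b$; the other case is symmetric. If it is central, take for $c$ whichever of $\half(\wt(\Pi)-j_1)$ and $\half\wt(\Pi)-j_1$ lies in the right class. In the odd case, take $c$ at distance $\half$ or $\frac32$ from $\half\wt(\Pi)$, as the first rule permits for a gap of length $2$. In both cases $c$ is independent of $\tau$ and $2c\neq\wt(\Pi)$.

Let $A$ have the new $a$'s as weights, and let $B$ have the negatives of the new $b$'s. In the odd case, choose the signs of the new block of rank one so that it is critical with whichever of $\Pi,\Sigma$ lies on the other side. If $(\Pi,\Sigma)$ is non-central, take $\Pi_0,\Sigma_0$ with the archimedean components of $\Pi,\Sigma$. All claims then follow from Lemma \ref{crit}.

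\emph{The central case.} Let $\wt(\Pi)+\wt(\Sigma)=0$. Then $J=\{0\}$ and we are not in the odd case. In each mirror pair of old $b$'s, one member is at distance at least $\frac32$ from its upper neighbour. This is clear if one of the members has a new upper neighbour. Otherwise the two distances add up to a gap of $\Pi$, which is at least $2$. Raise that member by $1$, and treat a letter which is its own mirror image in the same way. This defines the weights of $\Sigma_0$. Define $\Pi_0$ by lowering one member of each mirror pair of old $a$'s. At a real place, a character whose weight is shifted is also multiplied by $\mathrm{sgn}$. The purity weights change by $1$ or $2$, so the required pairs are non-central.
\end{proof}

Replacing $(\Pi,\Sigma)$ by $(\Pi|\cdot|^{1/2},\Sigma|\cdot|^{-1/2})$ if necessary, we assume from now on that the weights on $\GL_k$ lie in $\frac{k-1}2+\ZZ$ for $k=N+1$ and $k=N$.

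\section{A Birch Lemma for induced representations}\label{s:birch}

In this section $F$ is a non-archimedean local field. Put $G_k=\GL_k(F)$, with upper unipotent subgroup $U_k$ and mirabolic subgroup $P_k$. Write $|g|=|\det g|$, and let $\mathbf e_i$ be the standard row vectors. All representations are induced from irreducible generic ones. Their Whittaker functions are given by Jacquet integrals, for $\psi$ on unprimed and for $\psi^{-1}$ on primed representations. On $G_{k+1}\times G_k$ put
\[
Z(s,W,W')=\int_{U_k\backslash G_k}W(\diag(g,1))W'(g)|g|^{s-1/2}dg .
\]
We use the functional equations and the multiplicativity of $\gamma$-factors from \cite[Theorems 2.7 and 3.1]{JPSS}.

\subsection{Unramified twists}

\begin{lemma}\label{poly}
Twist the inducing representations $\pi_i,\pi'_k$ by unramified characters with parameters $y=(y_i,y'_k)$, and let $W_y,W'_y$ come from translates of flat sections. Then
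\[
Z^\circ(s,y)=Z(s,W_y,W'_y)\Big/\prod_{i,k}L(s,\pi_iy_i\times\pi'_ky'_k)
\]
is a Laurent polynomial in $y$ and $q^{-s}$. Its coefficients are algebraic if the data are defined over $\Qb$. If both induced representations are irreducible at $y$, then $Z^\circ(\half,y)\neq0$ for suitable translates of any two non-zero sections.
\end{lemma}

\begin{proof}
The values of $W_y$ and $W'_y$ are Laurent polynomials in $y$. On each set $|g|=q^{-i}$ the integral is a finite sum, which is empty for $i\ll0$, uniformly in $y$. So $Z^\circ$ is a Laurent series in $q^{-s}$ over $\CC[y^{\pm1}]$. At a point of irreducibility the denominator is the $L$-factor of the pair, so the series specializes to a polynomial. Countably many hypersurfaces cannot cover these points. Hence almost all coefficients vanish identically. The last claim is the definition of the $L$-factor.
\end{proof}

\subsection{The open orbit}

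Let $r$ be odd and $k_1,\dots,k_r\geq1$. Let $(\sigma_i,\sigma'_i)$ be representations of $G_{k_i}\times G_{k_i-1}$ for odd $i$, and of $G_{k_i-1}\times G_{k_i}$ for even $i$. Consider
\[
I=\Ind(\sigma_1\otimes\dots\otimes\sigma_r)\boxtimes\Ind(\sigma'_r\otimes\dots\otimes\sigma'_1),
\]
induced from the lower block triangular subgroup $\bar Q$ of $G=G_{N+1}\times G_N$, with Levi subgroup $M$. Let $H=G_N\subset G$ and $H_M=\prod_iG_{k_i-1}\subset M$ be the diagonal subgroups. Let $Z_M(s,\cdot)$ be the product of the zeta integrals of the pairs $(\sigma_i,\sigma'_i)$.

\begin{theorem}[Local Birch Lemma]\label{birch}
There is $z_0\in\GL_{N+1}(\ZZ)\times\{1\}$, depending only on the $k_i$, such that $\bar Qz_0H$ is open and $z_0Hz_0^{-1}\cap\bar Q=H_M$. For $\Phi\in I$ supported in $\bar Qz_0H$,
\[
\prod_{i<i'}\gamma(s,\sigma_i\times\sigma'_{i'},\psi)\cdot Z(s,W_\Phi)=\pm\int_{z_0^{-1}H_Mz_0\backslash H}Z_M(s,\Phi(z_0h))\,|h|^{s-1/2}\,dh .
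\]
The sign is a product of values at $-1$ of the central characters of the $\sigma_i$ and $\sigma'_i$. Its exponents and the measure $dh$ do not depend on the representations.
\end{theorem}

\begin{proof}
Write $\doteq$ for equality up to such signs and normalizations of measures. By Frobenius reciprocity, an equivariant functional on the sections supported in an open orbit is the integral of a functional on the fibre. We can read off the latter by evaluating on sections of total mass one concentrated near the base point. We do this for one pair $(\sigma,\sigma')=(\sigma_i,\sigma_i')$ at a time, with $k=k_i$.

Besides $Z$ we need the following form on $G_l\times G_l$, which is equivariant under $P_l$:
\[
\mathcal B(s,W,W')=\int_{U_l\backslash P_l}W(g)W'(g)|g|^{s-1}d_{\rm r}g .
\]
Two situations alternate. In both, $\pi=\Ind(\sigma\otimes\pi_0)$ lives on $G_{k+l}$, and $\pi'=\Ind(\pi_0'\otimes\sigma')$ with $\pi_0'$ on $G_l$.
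\begin{itemize}
\item[(a)] $(\sigma,\sigma')$ lives on $G_k\times G_{k-1}$, and the functional is $Z$.
\item[(b)] $(\sigma,\sigma')$ lives on $G_{k-1}\times G_k$, and the functional is $\mathcal B$.
\end{itemize}
Put $w=w_{k,l}=\left(\begin{smallmatrix}0&1_k\\1_l&0\end{smallmatrix}\right)$, and write $u(X)$ for upper block unipotent matrices. Define sections supported in open cells by
\[
f(u(X)w)=\phi(X)\,v\otimes v_0,\qquad f'(u(Y))=\phi'(Y)\,v_0'\otimes v' .
\]
Here $\phi$ and $\phi'$ have integral one, and $\phi'$ is supported so close to $0$ that these $u(Y)$ fix $f$. For $a\in G_{k-1}$ put
\[
\mathcal I(a)=\int_{U_l\backslash G_l}\int W_f\begin{pmatrix}g&0&0\\y&a&0\\0&0&1\end{pmatrix}W_{v_0'}(g)\,|g|^{s-k/2}\,dy\,dg .
\]
The functional equation for $G_{k+l}\times G_l$ reads
\begin{equation}\label{FE}
\gamma(s,\pi\times\pi_0')\,\mathcal I(a)\doteq\int_{U_l\backslash G_l}W_f(\diag(a,1,g)w)\,W_{v_0'}(g)\,|g|^{s-1+k/2}\,dg .
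\end{equation}
Below we unfold the Jacquet integral of $f'$. This converges absolutely if $\sigma'$ is twisted by $|\cdot|^t$, with first $\mathrm{Re}\,t$ and then $\mathrm{Re}\,s$ large. The resulting identities of rational functions extend to $t=0$ by Lemma \ref{poly}.

\emph{Case (a).} Unfolding gives
\[
Z(s,W_f,W_{f'})\doteq\int_{U_{k-1}\backslash G_{k-1}}\mathcal I(a)W_{v'}(a)|a|^{s-(l+1)/2}da .
\]
Let $\phi_1$ be the function of the last row of $X$ obtained by integrating $\phi$ over the other rows. The Jacquet integral of $f$ is
\[
W_f(\diag(a,1,g)w)=|a|^{l/2}|g|^{-k/2}W_v(\diag(a,1))W_{v_0}(g)\int\phi_1(y)\psi^{-1}(yg^{-1}\,{}^t\mathbf e_1)\,dy .
\]
So the integral in \eqref{FE} is the dual side of the functional equation for $\pi_0\times\pi_0'$ on $G_l\times G_l$, with Schwartz function $\phi_1$. Since $\gamma(\pi\times\pi_0')=\gamma(\sigma\times\pi_0')\gamma(\pi_0\times\pi_0')$, we obtain
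\[
\gamma(s,\sigma\times\pi_0')Z(s,W_f,W_{f'})\doteq Z(s,W_v,W_{v'})\int_{U_l\backslash G_l}W_{v_0}(g)W_{v_0'}(g)\phi_1(\mathbf e_lg)|g|^sdg .
\]
Let $\phi$ be concentrated near the matrix $X_0$ with last row $\mathbf e_l$ and other rows zero. Then the last integral is $\doteq\mathcal B(s,W_{v_0},W_{v_0'})$.

An element $\left(\begin{smallmatrix}g&0\\y&a\end{smallmatrix}\right)$ fixes the base point $(u(X_0)w,1)$ if and only if $y=0$ and $\mathbf e_lg=\mathbf e_l$. So the stabilizer is $G_{k-1}\times P_l$. It acts through the Levi subgroups, and the orbit is open by a dimension count.

\emph{Case (b).} Unfolding gives
\[
\mathcal B(s,W_f,W_{f'})\doteq\int_{U_{k-1}\backslash G_{k-1}}\mathcal I(a)W_{v'}(\diag(a,1))|a|^{s-1-l/2}da ,
\]
and now
\[
W_f(\diag(a,1,g)w)=|a|^{\frac{l+1}2}|g|^{-\frac{k-1}2}W_v(a)W_{v_0}(\diag(1,g))\int\phi(X)\psi^{-1}(\mathbf e_{k-1}aX\,{}^t\mathbf e_1)\,dX .
\]
Multiplying $W_{v'}(\diag(a,1))$ by the last value of $\psi^{-1}$ amounts to translating $v'$ by the unipotent matrix with last column $X\,{}^t\mathbf e_1$. This has no effect if $\phi$ is concentrated near $0$. The functional equation for $\pi_0\times\pi_0'$ on $G_{l+1}\times G_l$ then gives
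\[
\gamma(s,\sigma\times\pi_0')\,\mathcal B(s,W_f,W_{f'})\doteq Z(s,W_{v'},W_v)\,Z(s,W_{w_{1,l}^{-1}v_0},W_{v_0'}).
\]
The base point is $(\diag(1_{k-1},w_{1,l}^{-1})w,1)$. Its stabilizer in $P_{k+l}$ consists of the matrices $\diag(g,a,1)$. It acts diagonally through the Levi subgroups, and the orbit is again open.

Apply (a) and (b) alternately for $i=1,\dots,r-1$, and let $z_0$ be the product of the base points. Choose the concentrated sections in the reverse order. The functional on the fibre is then $Z_M$ divided by the stated product of $\gamma$-factors.
\end{proof}

\section{Eisenstein cohomology}\label{s:eis}

We return to the number field $F$ and regard $G=\GL_{N+1}\times\GL_N$ and $H=\GL_N$ as groups over $\QQ$. Let $(\pi,\pi')$ be a balanced pair. Assume that no two blocks of $\pi$, and no two blocks of $\pi'$, differ by a power of $|\cdot|$. For our pairs this follows from \eqref{ell}. We state definitions for $\pi$, of rank $k$, and use primes for $\pi'$.

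Let $I(\pi)$ be induced from the blocks, arranged by decreasing $\wt$. Let $V$ be the algebraic representation with the same infinitesimal character. Let $K_\infty$ be the product of $\RR_{>0}$ and the connected maximal compact subgroup. Put $X=\GL_k(F)\backslash\GL_k(\Ad_F)/K_\infty K_f$, with $K_f$ neat. The bottom degree is $b=r_1\lfloor k^2/4\rfloor+r_2k(k-1)/2$, where $(r_1,r_2)$ is the signature of $F$.

We fix characters $\varepsilon,\varepsilon'$ of $\pi_0(F_\infty^\times)$ with $\varepsilon\varepsilon'=\mathrm{sgn}^{N+1}$. The one for the member of odd rank is the central character of $I(\pi)_\infty\otimes V^\vee$. These signs are the same for all the pairs in Lemma \ref{completion}. \emph{In characteristic zero, cohomology always means the $\varepsilon$-part.}

\subsection{The archimedean modular symbol}

By the branching law, $V\otimes V'$ has an $H$-invariant vector $\mathsf v\neq0$. Together with the archimedean zeta integral at $\half$, it defines a pairing $\wp$ on the $(\mathfrak g,K_\infty)$-cohomology in degrees $b$ and $b'$. The integral is holomorphic at $\half$ by \cite[Theorem 2.3]{Ja}, because all pairs of blocks are critical.

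\begin{proposition}\label{arch}
For every arrangement of the blocks, the induced representation at infinity has no cohomology with coefficients in $V^\vee$ below degree $b$. The space $H^b(\mathfrak g,K_\infty;I(\pi)_\infty\otimes V^\vee)$ is a line, and $\wp\neq0$.
\end{proposition}

\begin{proof}
By the K\"unneth formula we may work at one place. Apart from the exception in the definition of a balanced pair, the $i$-th largest weight is paired with the $i$-th smallest. Then all arrangements give the irreducible generic cohomological representation of \cite[\S\S1.1, 2.1]{JLS}. Its cohomology is recalled there, and $\wp\neq0$ is \cite[Theorem 1.6]{JLS}.

In the exceptional case, the member of even rank, say $\pi$, has two characters among its inducing data. By Lemma \ref{crit} they induce a reducible representation of $\GL_2(\RR)$, whose constituents are a discrete series and a finite-dimensional representation. The two characters can be moved past the other factors, because their weights lie between the weights of each of these. Hence there is an exact sequence
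\[
0\to\rho\to I(\pi)_\infty\to\rho_1\to0
\]
with $\rho$ generic cohomological, and every other arrangement is filtered by $\rho$ and $\rho_1$.

By \cite[Theorem III.3.3]{BW}, the cohomology of $I(\pi)_\infty$ vanishes below degree $b$ and has dimension at most one in degree $b$. By \cite[Theorem 1.6]{JLS}, $\wp$ is non-zero on the image of the line $H^b(\rho)$. So $H^b(\rho)\to H^b(I(\pi)_\infty)$ is bijective. The long exact sequence now shows that $\rho_1$ has no cohomology below degree $b$.
\end{proof}

\subsection{Multiplicity one}

Let $S$ be a finite set of finite places outside which $\pi,\pi',\psi$ and the levels are unramified. A subscript $\pi$ denotes the generalized eigenspace of $\pi$ for the Hecke operators outside $S$.

\begin{proposition}\label{multone}
Eisenstein series embed $I(\pi)$ into the automorphic forms. On vectors unramified outside $S$, the Whittaker coefficient is a non-zero multiple of the product of the Jacquet integrals at $S$ and $\infty$. Moreover
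\[
H^b(X,V^\vee)_\pi\cong H^b(\mathfrak g,K_\infty;I(\pi)_\infty\otimes V^\vee)\otimes I(\pi)_f^{K_f},
\]
and $H^i(\partial_PX,V^\vee)_\pi=0$ for $i<b$ and every Borel--Serre stratum $\partial_PX$.
\end{proposition}

\begin{proof}
We are in the closed positive chamber, where the normalized intertwining operators are holomorphic \cite{MW89}. For the unitary twists of two different blocks, $L(s,\pi_i\times\pi_{i'}^\vee)$ is entire and has no zero in $\mathrm{Re}\,s\geq1$. So the Eisenstein series are holomorphic. The Whittaker coefficient is given by the Langlands--Shahidi formula \cite{Sh}.

By \cite[Theorem 18]{Fr}, cohomology is computed by automorphic forms. By \cite{JS}, only the cuspidal support of $\pi$ contributes to the $\pi$-part. No residual representation of a Levi subgroup has this support \cite{MW89}, and no Weyl element fixes it. So \cite[Theorem 14]{Fr} identifies the forms with this support with $I(\pi\otimes\mathcal P)$. Here $\mathcal P$ is the space of polynomials on the Lie algebra $\mathfrak a$ of the split centre of the inducing Levi subgroup, modulo scalars.

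For a finite-dimensional nilpotent $\mathfrak a$-module $E$, the representation $I(\pi\otimes E)$ is filtered by copies of $I(\pi)$. By Proposition \ref{arch} it has no cohomology below degree $b$, so its $H^b$ is left exact in $E$. The annihilator of $V$ in the centre of the enveloping algebra kills the cohomology. It acts through polynomials in $\mathfrak a$. These generate the maximal ideal at $0$, because the infinitesimal character is regular. Hence $E^{\mathfrak a}\subseteq E$ induces an isomorphism on $H^b$. Since $\mathcal P^{\mathfrak a}=\CC$, the formula follows.

The cohomology of $\partial_PX$ is computed in the same way by the representation induced from the automorphic forms on the Levi quotient of $P$. Its $\pi$-part is filtered by representations induced from the blocks of $\pi$ in various arrangements. Proposition \ref{arch} applies again.
\end{proof}

\subsection{Partially compact supports}

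Now $\pi$ is the member of rank $N+1$, and $\ell\in S$. Let $z$ be an element of the Bernstein centre \cite{Be} of $\GL_N(F_\ell)$, defined over $\Qb$ and supported on one component. Call $z$ \emph{admissible} if, for every non-empty proper partial sum $\pi^*$ of the blocks of $\pi$, it vanishes on each supercuspidal support containing that of $\pi_\ell^*|\cdot|^{1/2}$ or of $\pi_\ell^*|\cdot|^{-1/2}$. Call a subspace of $F_\ell^{N+1}$ \emph{special} if it lies in $F_\ell^N$ or contains the last basis vector.

\begin{lemma}\label{constant}
Let $z$ be admissible and $\varphi\in zI(\pi)$. Let $E\subset F^{N+1}$ be a proper non-zero subspace. The constant term $\varphi_E(g)$ along the stabilizer of $E$ vanishes whenever $E'=g_\ell^{-1}E$ is special.
\end{lemma}

\begin{proof}
The function $l\mapsto\varphi_E(lg)$ on the Levi quotient depends only on the image of $\varphi$ in the Jacquet module at $\ell$ for $E'$. By \cite[II.1.7]{MW95} it is a sum of Eisenstein series, indexed by the partial sums $\pi^*$ of rank $\dim E$.

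Suppose $E'\subseteq F_\ell^N$. The unipotent radical for $E'$ meets $\GL_N(F_\ell)$ in the unipotent radical of the stabilizer of $E'$ in that group. So $z$ acts on the Jacquet module through its image in the Bernstein centre of $\GL(E')\times\GL(F_\ell^N/E')$. On the term of $\pi^*$, the centre for $\GL(E')$ acts through the support of $\pi_\ell^*|\cdot|^{1/2}$; the twist is the ratio of the two normalizations. Hence $z$ acts by zero.

If $E'$ contains the last basis vector, argue in the same way with $F_\ell^{N+1}/E'=F_\ell^N/(E'\cap F_\ell^N)$ and the twist $|\cdot|^{-1/2}$.
\end{proof}

A point of the Borel--Serre boundary $\partial X$ is given by a rational flag, a point of the corresponding face, and an element $g\in\GL_{N+1}(\Ad_{F,f})$. Let $X^\natural$ be the union of $X$ and the boundary points for which each member of $g_\ell^{-1}(\text{flag})$ is a $K_\ell$-translate of a special subspace. It is the complement of a union of closed faces in $\overline X$. Put
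\[
H^i_\natural(X,-)=H^i(X^\natural,\partial X^\natural;-).
\]
This is the cohomology of a pair of finite homotopy type, and the Hecke operators away from $\ell$ act on it.

Let $g\in G(\Ad_f)$ have trivial component in $\GL_{N+1}(F_\ell)$. Let $L\subset H(\Ad_f)$ be a small compact open subgroup, and let $Y$ be the quotient of $H(\QQ)\backslash H(\Ad)/L$ by the connected maximal compact subgroup. It is an oriented manifold of dimension $b+b'$, and $h\mapsto hg$ maps it to $X\times X'$.

A Siegel set of $H$, including the central direction, lies in finitely many Siegel sets of $\GL_{N+1}$. Their flags arise by inserting the last basis vector into the standard flag of $F^N$, so they consist of special subspaces. Hence $Y\to X$ is proper, and the closure of its image in $\overline X$ lies in $X^\natural$. Pull-back, cup product and integration therefore define a pairing
\begin{equation}\label{pairing}
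H^b_\natural(X,\mathcal V)\times H^{b'}(X',\mathcal V')\to H_c^{b+b'}(Y,\mathcal V\otimes\mathcal V')\to R
\end{equation}
for local systems of modules over a ring $R$ and any morphism $\mathcal V\otimes\mathcal V'\to R$ on $Y$.

\begin{proposition}\label{period}
The map $H^b_\natural(X,V^\vee)_\pi\to H^b(X,V^\vee)$ is injective. For admissible $z$, each class with finite part in $zI(\pi)_f$ lifts to a Hecke eigenclass in $H^b_\natural(X,V^\vee)$. Suppose such a class and a class of $\pi'$ have archimedean parts $\omega,\omega'$ and joint finite Whittaker function $\otimes W_w$. Then \eqref{pairing}, formed with $\mathsf v$, sends them to
\[
\mathrm{vol}(L)^{-1}\,\wp(\omega,\omega')\cdot\Big(L^{S\infty}(s,\pi\times\pi')\prod_{w\in S}Z(s,g_wW_w)\Big)\Big|_{s=1/2}.
\]
\end{proposition}

\begin{proof}
Cover $\partial X^\natural$ by its closed faces of codimension one. Their intersections are homotopy equivalent to unions of components of strata. By Proposition \ref{multone} and the Mayer--Vietoris spectral sequence, $H^{b-1}(\partial X^\natural,V^\vee)_\pi=0$. This gives injectivity.

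Near a point of $\partial X^\natural$, the constant terms of $\varphi\in zI(\pi)$ for all members of its flag vanish, by Lemma \ref{constant}. Apply \cite[I.2.10]{MW95} to the largest of the corresponding simple roots. It shows that $\varphi$ and its derivatives decrease rapidly there. So the differential form of our class vanishes to infinite order along $\partial X^\natural$.

Such forms compute $H^\bullet_\natural$, and so do the forms which vanish near $\partial X^\natural$. Indeed, both give fine resolutions of the extension by zero (cf.\ \cite{Bo}). This provides the lift. By Stokes' theorem, \eqref{pairing} is the convergent integral over $Y$ of the two automorphic differential forms.

By Lemma \ref{constant} the standard constant terms of $\varphi$ vanish on the mirabolic subgroup. So $\varphi$ has there the Whittaker expansion of a cusp form. The integral of $\varphi\varphi'|\det|^{s-1/2}$ over $H(\QQ)\backslash H(\Ad)$ is entire, and for $\mathrm{Re}\,s\gg0$ it unfolds to the product of the local zeta integrals.
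\end{proof}

\section{Ordinary cohomology in families}\label{s:ord}

\subsection{Families}

Let $\pi(x)$, for $x\in\XX_J$, be one of $\Pi\boxplus Ax^{-1}$ and $\Sigma\boxplus Bx^{-1}$, or one of the \emph{constant} families $\Pi_0\boxplus A$ and $\Sigma_0\boxplus B$. Let $S$ contain $\ell$ and the places above $p$. Assume that $\Pi_0\boxplus A$ and $\Sigma_0\boxplus B$ induce irreducibly at every $w\in S$. Then so does $\pi(x)$ for generic $x$.

At each $v\mid p$, cut the decreasing sequence of weights into intervals: the runs of $\Pi$ or $\Sigma$, and single weights otherwise. This defines a standard parabolic subgroup $Q=MU$ of $\prod_{v\mid p}\GL_k(F_v)$, with opposite $\bar Q=M\bar U$. By Lemma \ref{runs} and section \ref{ss:aux}, for generic $x$,
\[
\pi(x)_p=\Ind_{\bar Q}(\sigma\otimes x\circ\delta),\qquad V_x=\Ind^{\rm alg}_{\bar Q}(V_M\otimes(\Nm\circ\delta)^j).
\]
Here $\sigma$ and $V_M$ are irreducible and independent of $x$. The map $\delta:M\to F_p^\times$ is the product of the inverses of the diagonal entries which are twisted by $x^{-1}$. The slopes strictly decrease from each interval to the next. On each interval their sum is the sum of the mean weights.

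By the theory of new vectors there is a compact open $M_0\subseteq M(\ZZ_p)$ such that $\sigma^{M_0}$ is a line $\CC v_0$. Put $U_0=U(\ZZ_p)$, and $K_p=\bar U(p^\beta)M_0U_0$ for a fixed large $\beta$. Let $t$ be central in $M$, with entries strictly decreasing powers of $p$.

Let $\mathcal S_x\subset\Ind_{\bar Q}(\sigma\otimes x\circ\delta)$ consist of the sections supported in $\bar QK_p$ whose values on $K_p$ lie in $\CC v_0$. Let $H^b_x$ be the limit of $H^b(X,V_x^\vee)$ over all levels at $p$. For generic $x$, Proposition \ref{multone} defines
\[
\theta_x\in\Hom_{K_p}(\mathcal S_x,H_x^b),\qquad\Phi\mapsto\omega_j\otimes W_\Phi\otimes\bigotimes_{w\nmid p\infty}W_{w,x}.
\]
Here $\omega_j$ is a fixed generator of the archimedean cohomology; note that $\pi(x)_\infty$ depends only on $j$. For $w\in S$, $W_{w,x}$ is the Jacquet integral of a flat section of new vectors defined over $\Qb$. For $w\notin S$ it is the normalized spherical function.

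\subsection{Control}

Let $\OO$ be the ring of integers of a large finite extension of $\QQ_p$. Put $R=\OO[[C]]$, with Jacobson radical $\mathfrak m$ and universal character $[\cdot]$. Choose an $M_0$-stable lattice $V_{M,\OO}$. Let $\mathcal C$ be the module of continuous functions
\[
\phi:K_p\to R\otimes V_{M,\OO},\qquad\phi(\bar uhg)=[\delta(h)]\,h\phi(g)\quad(\bar u\in\bar U(p^\beta),\ h\in M_0),
\]
and let $\mathcal D=\Hom_R(\mathcal C,R)$. Restriction identifies $\mathcal C$ with functions on $U_0$. The rule $(t^{-1}*\phi)(u)=\phi(tut^{-1})$ extends right translation to the monoid generated by $K_p$ and $t^{-1}$. So $\mathbf U=[K_ptK_p]$ acts on cohomology with coefficients in $\mathcal D$. The following proposition is a form of Hida's control theorem \cite{Hi98}.

\begin{proposition}\label{control}
The $\mathbf U$-ordinary part $\mathbf H$ of $H^b(X,\mathcal D)$ is finitely generated over $R$. For generic $x\in\XX_J$, its specialization at $x$ is the ordinary part of $\Hom_{K_p}(\mathcal S_x,H_x^b)$. The same holds for $H^b_\natural$.
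\end{proposition}

\begin{proof}
The chain complex of the $K_p$-cover of $X$, or of the pair $(X^\natural,\partial X^\natural)$, is homotopy equivalent to a bounded complex of finite free $\ZZ[K_p]$-modules. So the cohomology is computed by the $R$-dual of a complex $\mathcal C_\bullet$ whose terms are finite sums of copies of $\mathcal C$. On it, $\mathbf U$ is given by matrices over $\ZZ[K_pt^{-1}K_p]$; see \cite[\S4.2]{Ur}.

Modulo $\mathfrak m^i$, the complex is a union of finite $\mathbf U$-stable subcomplexes. So $\lim\mathbf U^{i!}$ exists and is an idempotent. Modulo $\mathfrak m$, a high power of $t^{-1}$ makes all translates of a given function constant on $U_0$, and these constant functions generate a finite submodule. Hence the ordinary part of $\mathcal C_\bullet$ is finite modulo $\mathfrak m$. It is a direct summand of a complex of completed free modules, so it consists of finite projective modules. After inverting a non-zero-divisor, the cohomology of its dual is projective and commutes with specialization.

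Multiplication of functions embeds $\mathcal S_x\otimes V_x$ into the specialization $\mathcal C_x\otimes\CC_p$. Its part of any large fixed level is finite-dimensional, is stable under the monoid, and contains the functions constant on $U_0$. By the same argument, the idempotent kills the quotient complex. This identifies the two ordinary parts.
\end{proof}

\subsection{Eisenstein families}

\begin{proposition}\label{family}
There are $u\in\mathbf H$ and functions $\mathsf n,\mathsf n_{\rm alg}$ with values in $\CC^\times$ such that, for generic $x$, the specialization of $u$ is $\mathsf n(x)\theta_x$ and $\mathsf n_{\rm alg}(x)\theta_x$ is defined over $\Qb$. For a constant family both functions can be taken constant.

Let the rank be $N+1$, let $g_\ell\in\GL_{N+1}(F_\ell)$, and let $z$ be admissible for all $\pi(x)$. Then there are a non-zero-divisor $d\in R$ and a class $u_\natural\in H^b_\natural(X,\mathcal D)$ which specializes, for generic $x$, to the lift of $d(x)\mathsf n(x)\,zg_\ell\theta_x$ given by Proposition \ref{period}.
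\end{proposition}

\begin{proof}
Let $\alpha(x)$ be the scalar by which $t$ acts on $\delta_{\bar Q}^{1/2}\otimes\sigma\otimes V_M\otimes x^\flat\circ\delta$, where $\delta_{\bar Q}$ is the modulus character. It is a $p$-adic unit, because slopes and weights have the same sum on each interval. So it is the specialization of some $\alpha\in R^\times$. For $\theta\in\Hom_{K_p}(\mathcal S_x,H^b_x)$, the equation $\mathbf U\theta=\alpha(x)\theta$ reads
\begin{equation}\label{eigen}
\theta(\Phi)=\sum_{y\in U_0/tU_0t^{-1}}yt\cdot\theta\big((t^{-1}y^{-1}\Phi)|_{\bar QK_p}\big).
\end{equation}
It holds for $\theta_x$, since the sets $\bar QK_pt^{-1}y^{-1}$ partition $\bar QK_p$.

We claim that $\theta_x$ spans the space of solutions of \eqref{eigen} which have the Hecke eigenvalues of $\pi(x)$ outside $S$ and are fixed by the new vector groups at the places $w\nmid p$ in $S$. By Proposition \ref{multone} we may regard such a $\theta$ as a map to $\pi(x)_p$. By iterating \eqref{eigen} we see that it is determined by its value on the section equal to $v_0$ on $U_0$.

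This value is fixed by $U_0$, transforms by $x\circ\delta$ under $M_0$, and is an eigenvector of $\sum yt$ with non-zero eigenvalue. Such vectors inject into the Jacquet module for $U$. There $t$ acts on their images as on $\sigma\otimes x\circ\delta$. By the geometric lemma and the strict decrease of the slopes, the eigenvalue of $t$ on every other constituent has a different valuation. Since $\sigma^{M_0}$ is a line, the claim follows.

These conditions are defined over $\Qb$, which gives $\mathsf n_{\rm alg}$. The eigenvalues are specializations of elements of $R$, so the same conditions cut out a submodule of $\mathbf H$. As $\mathbf H$ is finitely generated, it is the kernel of finitely many operators. Kernels and cokernels of maps of finitely generated $R$-modules commute with generic specialization. So this submodule has rank one on every component, and we take for $u$ an element which is non-torsion on each. For a constant family, argue over $\OO$ and extend scalars.

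Finally, consider the map to $\mathbf H$ from the Hecke eigenspace in the ordinary part of $H^b_\natural(X,\mathcal D)$, at a level fixing $zg_\ell u$. By Proposition \ref{period}, the image of $zg_\ell u$ in the cokernel specializes to zero for generic $x$. The lifts are ordinary because they are unique. So a non-zero-divisor $d$ kills this image, which gives $u_\natural$. Uniqueness also identifies its specializations.
\end{proof}

\section{The pairing of two families}\label{s:measures}

Write the pair $P_i(x)$ of Lemma \ref{completion} as $(\pi(x),\pi'(x)x^e)$, with families as in section \ref{s:ord}. Here $e=1$ for $i=0$, and $e=0$ otherwise. For $\eta,\eta'\in\XX_{\{0\}}$ we consider more generally
\begin{equation}\label{twisted}
\big(\pi(x\eta),\ \pi'(x\eta')x^e\big).
\end{equation}
A pair of blocks in \eqref{twisted} is \emph{constant} if the twists by $x$ cancel. By Lemma \ref{completion}, constant pairs are non-central. We assume that they are \emph{disjoint at $p$}: above $p$, no supercuspidal constituent of one block is an unramified twist of the dual of a constituent of the other. Let $\LL_i(x)$ be the product of $\LL$ over the non-constant pairs. Thus
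\[
\LL_0(x)=\LL(\Pi,\Sigma x)\,\LL\big(A,B(x\eta\eta')^{-1}\big),
\]
and for $\eta=\eta'=1$,
\[
\LL_1(x)=\LL(Ax^{-1},\Sigma_0\boxplus B),\qquad\LL_2(x)=\LL(\Pi_0\boxplus A,Bx^{-1}).
\]

\emph{Test data} consist of elements $g_w\in G(F_w)$, for the places $w\nmid p$ in $S$, and an admissible $z$. Translate the new vectors by the $g_w$ and then apply $z$. Let $Z^\circ(x,\eta,\eta')$ be the product of the resulting integrals $Z^\circ(\half,\cdot)$ for \eqref{twisted}. By Lemma \ref{poly}, it is a Laurent polynomial over $\Qb$ in the values of $x,\eta,\eta'$ on uniformizers. The operator $z$ contributes its value on the contragredient of the second member of \eqref{twisted} at $\ell$.

\begin{theorem}\label{measure}
Fix test data, and let $d$ be as in Proposition \ref{family}. For $\eta,\eta'$ as above there are $\mathsf m\in\Lambda$ and $\kappa\in\CC^\times$ such that
\[
\mathsf m(x)=\kappa\,c_i(j)\,d(x\eta)\,\mathsf n(x\eta)\,\mathsf n'(x\eta')\,Z^\circ(x,\eta,\eta')\,\LL_i(x)
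\]
for every $x\in\XX_J$ for which $x\eta$ and $x\eta'$ avoid the thin sets of Proposition \ref{family}. For these $x$, the right hand side is algebraic if $d\mathsf n$ and $\mathsf n'$ are replaced by $\mathsf n_{\rm alg}$ and $\mathsf n'_{\rm alg}$. The number $c_i(j)\neq0$ depends only on $j$, on the archimedean components, and on the positions in Lemma \ref{completion}.
\end{theorem}

\begin{proof}
Twist the classes $u_\natural$ and $u'$ and their coefficient modules by $\eta$ and $\eta'$. Denote by $Q,\delta,\mathcal C,\mathcal S_x,V_x$ the products of the two sets of data.

At each $v\mid p$, cut $(ab)^Na$ into intervals. These are the runs of whichever of $\Pi,\Sigma$ occur in the pair, each with the letters inserted into it, and single letters otherwise. All intervals have odd length. By induction in stages they define data $(\sigma_i,\sigma_i')$ as in Theorem \ref{birch}, for a parabolic subgroup $\bar Q_1\supseteq\bar Q$ with Levi subgroup $M_1$.

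Within an interval only constant pairs occur. Hence $\delta=\det^{-e}$ on $H_{M_1}$, and
\[
\Delta(\bar qz_0h)=\delta(\bar q)\det(h)^{-e}
\]
is a well-defined algebraic map from the open set $\mathcal U=\bar Q_1z_0H(\QQ_p)$ to $F_p^\times$.

\emph{The algebraic vector.} For $j\in J$, the branching law gives $0\neq\mathsf v_j\in V_x$ on which $H$ acts by $(\Nm\det)^{-ej}$. Regard it as a function with values in the inducing representation of $M_1$. It is determined by its value at $z_0$. This value is fixed by $H_{M_1}$, so it is unique up to a scalar, again by the branching law. We may therefore normalize these vectors over $\Qb$ so that $\mathsf v_j=\mathsf v_0\cdot\Nm(\Delta)^j$ on $\mathcal U$.

\emph{The smooth vector.} By disjointness, $Z_{M_1}(s,\cdot)$ is holomorphic and non-zero at $\half$. So the orbit integral $\mathcal J$ in Theorem \ref{birch} is a non-zero functional at $s=\half$ and $x=1$. Since $v_0$ generates $\sigma$, every section supported in $\mathcal U$ is a sum of translates of elements of $\mathcal S_1$, each supported in $\mathcal U$. Choose $\Phi\in\mathcal S_1$, defined over $\Qb$, and $g_p\in G(\QQ_p)$ such that $g_p\Phi$ is supported in $\mathcal U$ and $\mathcal J(g_p\Phi)\neq0$.

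\emph{The measure.} After scaling by a power of $p$, the function
\[
\phi(g)=\Phi(g)\,\mathsf v_0(gg_p^{-1})\,[\Delta(gg_p^{-1})]
\]
lies in $\mathcal C$. For $h$ in a small compact open subgroup of $H(\QQ_p)$, the element $g_p^{-1}hg_p$ multiplies it by $[\det h]^{-e}$. So $h\mapsto[\det h]^e\phi$ is a section on $Y$ of the pull-back of $\mathcal C$ under translation by $(g_p,(g_w))$. Here the component of $g_\ell$ in $\GL_{N+1}$ is omitted, since it is already part of $u_\natural$. This section is a morphism $\mathcal D\otimes\mathcal D'\to R$, and \eqref{pairing} applied to $u_\natural$ and $u'$ gives $\mathsf m\in R$.

\emph{Specialization.} At $x$, the function $\phi$ becomes $\Phi_x\otimes g_p^{-1}\mathsf v_j$, where $g_p\Phi_x=(g_p\Phi)\cdot x(\Delta)$. By Propositions \ref{family} and \ref{period}, $\mathsf m(x)$ is a constant multiple of
\[
d(x\eta)\,\mathsf n(x\eta)\,\mathsf n'(x\eta')\cdot\wp_j\cdot Z_p(\half)\cdot Z^\circ(x,\eta,\eta')\cdot L^{(p\infty)}(\half).
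\]
Here $L$ is the $L$-function of \eqref{twisted}, and $\wp_j\neq0$ by Proposition \ref{arch}. The factor $Z_p$ is the zeta integral of $g_p\Phi_x$ twisted by $x(\det)^e$.

At $z_0h$ this twist cancels $x(\Delta)$, and $Z_{M_1}$ does not depend on $x$. So by Theorem \ref{birch}, $Z_p(\half)$ is $\pm\mathcal J(g_p\Phi)$ divided by a product of $\gamma$-factors. Those of the constant pairs are independent of $x$, and are finite and non-zero by disjointness. The local constituents of a non-constant pair lie in different intervals, and their product has positive slope exactly when the $a$'s come first. So the remaining $\gamma$-factors are those in $\LL_i(x)$. The $L$-values of the constant pairs are non-zero by \eqref{nonvan}.

The sign is a constant times $x_p(y)=x^\flat(y)\Nm(y)^{-j}$, where $y\in F_p^\times$ has entries $\pm1$ depending only on the intervals. Absorb the unit $[y]$ into $\mathsf m$. Absorb $\Nm(y)^{-j}$, $\wp_j$ and the inverse of the archimedean factor of $\LL_i$ into $c_i(j)$. This proves the formula.

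The section $\Phi_x\otimes\mathsf v_j$ is defined over $\Qb$. So the same pairing of classes defined over $\Qb$ is algebraic, which proves the remaining claim.
\end{proof}

\section{$p$-adic $L$-functions}\label{s:L}

Call a function on a subset of $\XX$ \emph{meromorphic} if it agrees generically with an element of the total ring of fractions of $\Lambda$. Call it \emph{invertible} if this element is a unit.

\subsection{Hecke characters}

The following theorem collects known results.

\begin{theorem}\label{hecke}
Let $\xi$ be a Hecke character of a number field $K$, with weights in $\half+\ZZ$, for which $\half$ is critical. Suppose that the sign of its weight at $\tau$ depends only on $v(\tau)$. Then $x\mapsto\LL(\xi,x)$, on the critical characters of $K$, is invertible and takes values in a line $\Qb\,\Omega_\xi$.
\end{theorem}

\begin{proof}
For totally real $K$ this is due to Siegel, Klingen and Deligne--Ribet \cite{DR}, combined with the functional equation and \eqref{nonvan}.

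Otherwise $K$ contains a largest CM field $K_1$. Algebraicity and interpolation by a measure are due to Katz and Hida--Tilouine \cite{Ka,HT} if $K=K_1$, and to Kings and Sprang \cite{KS} in general. The measure interpolates all critical characters of the same CM type. Every component contains such characters which are non-central and ramified above $p$. So the measure is a non-zero-divisor, by \eqref{nonvan}.

For $K\neq K_1$ the formula of \cite{KS} contains a ratio of periods which depends only on $K$ and on the infinity type. We check that this does not affect the normalization in $j$. The ratio cancels in $\LL(\xi\rho,x)/\LL(\xi,x)$ for $\rho$ of finite order, so these quotients are invertible. Hence it suffices to test the normalization on characters lifted from $K_1$. By Brauer induction,
\[
\Ind_K^{K_1}1-[K:K_1]\cdot1=\sum n_i\Ind_{E_i}^{K_1}(\rho_i-1).
\]
The function $\LL$ is inductive in degree zero. So the value over $K$, divided by the $[K:K_1]$-th power of the value over $K_1$, is a product of powers of such quotients over the fields $E_i$. This reduces the normalization to the CM case.
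\end{proof}

For two dihedral sums in a balanced pair, $\LL$ is a product of such functions over $K$ or $F$, restricted to characters of $F$. We may twist the underlying Hecke characters by generic characters of finite order unramified outside $p$. After such twists, any finitely many of these restrictions are invertible.

\subsection{The case $m=n$}

Call a point $x_0$ of the character space \emph{bad} if $m=n$ and if, at every unramified $\ell\nmid p$, the representation $\Sigma_\ell^\vee x_{0,\ell}^{-1}$ is isomorphic to $\Pi_\ell|\cdot|^{1/2}$ or to $\Pi_\ell|\cdot|^{-1/2}$.

\begin{lemma}\label{bad}
There are only finitely many bad points, and no critical $x\in\XX$ is bad. If there is a bad point, the character space has dimension at least $2$.
\end{lemma}

\begin{proof}
A bad point has finitely many possible values on each Frobenius element, and finitely many of these elements generate $C$ topologically. If $x\in\XX$ is bad, the absolute values of the central characters show that the exponent $\pm\half$ is independent of $\ell$. Strong multiplicity one and Lemma \ref{crit} then show that $x$ is not critical.

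If there is a bad point, then $\Pi\times\Pi^\vee$ and $\Sigma\times\Sigma^\vee$ have the same parameters almost everywhere. Twist both by a Hecke character which is highly ramified at the remaining finite places, and whose archimedean components are $|\cdot|^{\sqrt{-1}\,t_u}$ up to signs, with distinct real $t_u$. The functional equations show that the two $\gamma$-factors at each archimedean place have the same zeros. These zeros determine the largest difference of two weights, so $a_{\tau,1}-a_{\tau,m}=a'_{\tau,1}-a'_{\tau,m}$. Thus no word begins and ends with the same letter. By Lemma \ref{crit}, $F_1$ is a CM field, so $C$ has rank at least $2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $J$ consist of two consecutive critical exponents, or of the only one. After twisting $\Sigma$ by an element of $\XX$, we are in the situation of Lemma \ref{completion}. Fix a point $x_0$ of the character space which is not bad.

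\emph{Step 1: the auxiliary data.} Choose $\ell\nmid p$ unramified for $\Pi$ and $\Sigma$. If $m=n$, choose it with $\Sigma_\ell^\vee x_{0,\ell}^{-1}\not\cong\Pi_\ell|\cdot|^{\pm1/2}$. Take $A,B,\Pi_0,\Sigma_0$ from Lemma \ref{completion}, and fix $S$. Twist the underlying Hecke characters generically, without new ramification outside $p$. Then the irreducibility assumption of section \ref{s:ord} holds, the constant pairs of $P_1$ and $P_2$ are disjoint at $p$, and the functions $\LL_1$, $\LL_2$ and $\LL(A,Bx^{-1})$ are invertible.

For each $P_i$, let $z$ be supported on the Bernstein component of the contragredient of the second member at $\ell$. By \eqref{ell}, admissibility imposes no condition for partial sums which contain an auxiliary block. The only other partial sum is $\Pi$. It imposes a condition only for $P_0$ with $m=n$, since otherwise the component contains fewer than $m$ unramified characters.

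In that case, let $z$ be a symmetric polynomial over $\Qb$ in the $n$ unramified parameters which vanishes at those of $\Pi_\ell|\cdot|^{\pm1/2}$, but not at those of $\Sigma_\ell^\vee x_{0,\ell}^{-1}$. In all other cases, let $z$ be the idempotent of the component.

\emph{Step 2: the normalizing functions.} From now on $\mathsf n$ and $\mathsf n'$ belong to $\Pi\boxplus Ax^{-1}$ and $\Sigma\boxplus Bx^{-1}$. Apply Theorem \ref{measure} to $P_1$ and $P_2$ with $\eta=\eta'=1$. By Lemma \ref{poly} we can choose test data for which each local factor of $Z^\circ$ is a non-zero polynomial. The other family in each of these pairs is constant. Hence
\[
c_1(j)\,\mathsf n(x)\quad\text{and}\quad c_2(j)\,\mathsf n'(x)\quad\text{are invertible.}
\]
By the same theorem and Theorem \ref{hecke}, each of $c_1(j)\mathsf n_{\rm alg}(x)$ and $c_2(j)\mathsf n'_{\rm alg}(x)$ lies generically in a single $\Qb$-line.

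\emph{Step 3: a denominator which does not vanish at $x_0$.} Consider $P_0$. At each $w\nmid p$ in $S$, both members of \eqref{twisted} are irreducible for $x=x_0$ and suitable values of $\eta$ and $\eta'$. So by Lemma \ref{poly} there are test data with $Z^\circ(x_0,\eta,\eta')\neq0$ for generic $(\eta,\eta')$. Put $c=c_0/(c_1c_2)$. Theorem \ref{measure} gives
\begin{equation}\label{final}
\mathsf m(x)=\kappa\,c(j)\LL(\Pi,\Sigma x)\cdot Z^\circ(x,\eta,\eta')\cdot(dc_1\mathsf n)(x\eta)\cdot(c_2\mathsf n')(x\eta')\cdot\LL\big(A,B(x\eta\eta')^{-1}\big).
\end{equation}
The last three factors are translates of invertible functions which do not depend on $\eta$ and $\eta'$. The thin sets excluded in Theorem \ref{measure} do not depend on them either. So there is one thin set, the zero set of a non-zero-divisor, outside which the theorem applies and all three functions are given by holomorphic functions without zeros.

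Now choose $(\eta,\eta')$ generically. Then $x_0\eta$, $x_0\eta'$ and $x_0\eta\eta'$ avoid this set, $Z^\circ(x_0,\eta,\eta')\neq0$, and the constant pairs $(\Pi,B\eta'^{-1})$ and $(A\eta^{-1},\Sigma)$ are disjoint at $p$.

By \eqref{final}, $c(j)\LL(\Pi,\Sigma x)$ is given, outside a thin set which does not contain $x_0$, by a fraction whose denominator does not vanish at $x_0$. By the algebraicity in Theorem \ref{measure} and in Step 2, we may arrange in the same way that these values lie in a single $\Qb$-line.

\emph{Step 4: $c$ is constant.} Let $\Pi_1,\Sigma_1$ be dihedral sums with the archimedean components of $\Pi,\Sigma$. Twist them generically, so that they induce irreducibly at the places in $S$ and $\LL(\Pi_1,\Sigma_1x)$ is invertible. They satisfy the conclusion of Lemma \ref{runs} for the same words.

Sections \ref{s:eis}--\ref{s:measures} and Steps 1--3 apply to $(\Pi_1,\Sigma_1)$, with auxiliary data of the same weights, signs and positions. Cuspidality of $\Pi$ and $\Sigma$ played no role there, and the idempotent $z$ is now admissible by \eqref{ell}. The functions $c_i$ are the same as before. So both $\LL(\Pi_1,\Sigma_1x)$ and $c(j)\LL(\Pi_1,\Sigma_1x)$ are meromorphic. Since each $\XX_{\{j\}}$ is Zariski dense, $c(j)$ is independent of $j\in J$.

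\emph{Step 5: conclusion.} Thus $\LL(\Pi,\Sigma x)$ is meromorphic on $\XX_J$. The fraction $\mu$ which represents it is determined by its values on a single $\XX_{\{j\}}$. So it depends neither on $x_0$ nor on $J$, because the sets $J$ overlap and cover the interval of Lemma \ref{crit}.

By Step 3, $\mu$ is holomorphic at every point which is not bad. By Lemma \ref{bad} and normality it is holomorphic everywhere. It is a quotient of two bounded functions, and the Gauss norms on closed polydiscs are multiplicative. So $\mu$ is bounded, that is, $\mu\in\Lambda$. A critical $x_0\in\XX$ is not bad, so Step 3 gives $\mu(x_0)=\LL(\Pi,\Sigma x_0)$.

If $\mu=0$, put $\Omega=1$. Otherwise, on each $\XX_{\{j\}}$, the complement of any two of the thin sets of Step 3 contains a point where $\mu\neq0$. So the $\Qb$-lines of Step 3 all coincide, and we let $\Omega$ be a generator. Then $\mu_{\Pi\times\Sigma}=\mu/\Omega$ has the required properties. It is unique because the characters of finite order are Zariski dense. \qed

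\end{document}
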